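\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\def\Eb{\mathbb{E}}
\def\Pb{\mathbb{P}}
\def\Rb{\mathbb{R}}
\def\Zb{\mathbb{Z}}
\def\Cc{\mathcal{C}}
\def\Ec{\mathcal{E}}
\def\Ic{\mathcal{I}}
\def\Kc{\mathcal{K}}
\def\ind{\mathbf{1}}
\def\eps{\varepsilon}
\def\trel{t_{\rm rel}}
\def\tmix{t_{\rm mix}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{Stochastic quantisation of the two-dimensional\\ continuum Ising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Glauber dynamics of the critical two-dimensional Ising model, run on the scale of its relaxation time, has subsequential scaling limits. Each limit is a reversible Markov process with H\"older continuous paths and unit spectral gap, whose equilibrium is the continuum magnetisation field of Camia, Garban and Newman. We also show that the relaxation and mixing times of a square agree up to constants across all boundary conditions, so that the critical dynamics has no cutoff.
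\end{abstract}

\tableofcontents

\section{Introduction}

The equilibrium of the critical planar Ising model has a precise continuum description. Its spin correlations converge to conformally covariant limits \cite{CHI}, and its magnetisation field converges to a non-Gaussian random distribution \cite{CGN}. The theory of dynamic critical phenomena \cite{HH} predicts a similar description for Glauber's dynamics \cite{Gl}: each length scale should carry a single time scale, on which the magnetisation field evolves autonomously.

For Kac interactions, Mourrat and Weber \cite{MW} proved convergence of the dynamics to the $\Phi^4_2$ equation, which is close to Gaussian on small scales. The nearest-neighbour model has no such reference point. Lubetzky and Sly \cite{LS12} proved that its relaxation time in a square of side $N$ lies between $cN^{7/4}$ and $N^C$. The lower exponent was raised to $2$ in \cite{MSW}; see also \cite{Hu} for relaxation in infinite volume. A continuum limit needs more than exponents, because an unbounded error in the unit of time could leave it frozen or instantly mixing.

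Bowditch and Sun \cite{BS} constructed the continuum random field Ising model (RFIM). They asked whether the continuum Ising measures can be obtained as equilibria of stochastic evolutions, as in the stochastic quantisation of $\Phi^4$ theory. In this paper we construct such an evolution for the pure model, directly from the Glauber dynamics. The near-critical RFIM of \cite{BS} is our main tool.

\paragraph*{The Ising model}
Let $\beta_c=\log(1+\sqrt2)/2$. For finite $V\subset\Zb^2$ with external boundary $\partial V$, a boundary condition $\xi\in[-1,1]^{\partial V}$ and a field $h\in\Rb^V$, define a law on $\{\pm1\}^V$ by
\[
\pi^\xi_{V,h}(\sigma)\propto\exp\Big(\beta_c\sum_{x\sim y\text{ in }V}\sigma_x\sigma_y+\beta_c\sum_{x\in V,\,y\in\partial V,\,x\sim y}\sigma_x\xi_y+\sum_{x\in V}h_x\sigma_x\Big).
\]
The choice $\xi\equiv0$ is the free boundary condition. We omit $h$ when it vanishes. We write $\pi$ for the infinite-volume measure and $\pi_h$ for its tilt by a finitely supported field. Let $R_N=\{1,\dots,N\}^2$ and $\Lambda_n=[-n,n]^2\cap\Zb^2$.

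\paragraph*{Glauber dynamics}
Each spin is resampled at rate one from its conditional law given the other spins. The Dirichlet form is
\[
\Ec(f)=\sum_{x}\Var_{\{x\}}(f),\qquad\text{where}\quad \Var_A(f):=\Eb\big[\Var(f\mid\sigma_{A^c})\big].
\]
The relaxation time $\trel(V,\xi)$ is the best constant in $\Var(f)\le\trel\,\Ec(f)$ under $\pi_V^\xi$. The mixing time $\tmix(V,\xi)$ is the first time at which the total variation distance to $\pi^\xi_V$ is at most $1/4$ from every initial state. Let $T(N)$ be the maximum of $\trel(R,\xi)$ over all rectangles $R$ with at most $N$ sites per side and all $\xi$.

\paragraph*{Magnetisation field}
Let $\Omega=(0,1)^2$ and $a=1/(N+1)$. Let $X$ be the stationary dynamics for $\pi^+_{R_N}$, and put $\tau_a=\trel(R_N,+)$. With $S_a(y)$ the square of side $a$ centred at $y$, define
\[
\Phi^a_t:=a^{-1/8}\sum_{x\in R_N}X_{t\tau_a}(x)\,\ind_{S_a(ax)}.
\]
By \cite{CGN,FM}, the law of $\Phi^a_0$ converges as $a\downarrow0$ to the continuum Ising measure $\mu_\Omega$. The convergence holds in the local Besov-H\"older space $\Cc^\alpha_{loc}(\Omega)$ for every $\alpha<-1/8$.

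\paragraph*{Statement}
Our first result constructs the continuum dynamics.

\begin{thm}\label{t:lim}
Let $\alpha<-1/8$. The processes $(\Phi^a_t)_{t\ge0}$ are tight in the Skorokhod space $D([0,\infty),\Cc^\alpha_{loc}(\Omega))$. Every limit point $\Phi$ as $a\downarrow0$ has the following properties.
\begin{enumerate}
\item[(i)] Its paths are almost surely locally H\"older continuous, in each seminorm of $\Cc^\alpha_{loc}(\Omega)$.
\item[(ii)] It is a stationary reversible Markov process with marginal law $\mu_\Omega$.
\item[(iii)] Its semigroup $(P^\Omega_t)$ has spectral gap exactly $1$ in $L^2(\mu_\Omega)$. Moreover, for absolute constants $c,C>0$,
\[
\|P^\Omega_tF-\mu_\Omega(F)\|_{L^\infty(\mu_\Omega)}\le Ce^{-ct}\|F\|_{L^\infty(\mu_\Omega)}.
\]
\end{enumerate}
\end{thm}

The Markov property is a substantial part of the statement, since passing to the limiting field discards all microscopic information. Our second result, on which the first rests, says that a square has only one time scale.

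\begin{thm}\label{t:time}
There are $c,C>0$ such that, for all $N\ge1$ and all boundary conditions $\xi$,
\[
cT(N)\le\trel(R_N,\xi)\le T(N),\qquad cT(N)\le\tmix(R_N,\xi)\le CT(N).
\]
Furthermore, $T(n)\le C(n/N)^{7/4}T(N)$ for all $1\le n\le N$.
\end{thm}

Reaching total variation distance $\eps$ takes time at least $\trel\log(1/2\eps)$. Theorem~\ref{t:time} therefore rules out cutoff at $\beta_c$ for every sequence of boundary conditions. This agrees with the mean-field model \cite{DLP}, and contrasts with the cutoff proved for $\beta<\beta_c$ in \cite{LS13}.

\paragraph*{Discussion}
The closest precedent is the scaling limit of dynamical percolation by Garban, Pete and Schramm \cite{GPS18}. There the sites evolve independently and the time scale is given by a static arm probability. No such formula is available here. We follow instead the plan used for Brownian motion on the Sierpi\'nski carpet \cite{BB,KZ}, which is to match a Poincar\'e constant with a capacity without computing either.

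In our setting this means finding an observable that varies on the time scale $T(N)$, depends only on spins in the bulk, and responds to the boundary condition. Averages of translates of such an observable approximate the magnetisation field, in the spirit of \cite{GPS13}. The difficulty is that the slowest mode of a box depends on all of its spins.

To localise this mode, we write the Ising measure as a mixture of RFIMs. This is Eldan's stochastic localisation \cite{El}; a related decomposition gives log-Sobolev inequalities in \cite{BD}. A near-critical random field in an annulus screens the inside from the outside, and monotonicity passes the screening on to the dynamics. The RFIM is singular with respect to the pure model in the limit \cite[Theorem 1.2]{BS}, so the field has to be coarse-grained before Dirichlet forms can be compared. Screening also shows that every slow observable is close to a function of the magnetisation field, which yields the Markov property.

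For independent disorder, screening at strength $N^{-7/8}$ was proved by Ding, Huang and Xia \cite{DHX}. Our field is correlated with the spins, and we give a separate argument for it.

\paragraph*{Open problems}
We do not prove that the limit point in Theorem~\ref{t:lim} is unique, and we do not describe it by an equation. On the carpet, uniqueness was a separate theorem \cite{BBKT}. Its proof uses differences of Dirichlet forms, which need not retain the monotonicity we rely on. Conformal covariance of the dynamics is also open, as is the corresponding construction for the continuum RFIM.

\paragraph*{Organisation}
Section~\ref{s:pre} collects equilibrium estimates. Section~\ref{s:scr} treats screening, and Section~\ref{s:slow} treats local slow observables. Theorem~\ref{t:time} is proved in Section~\ref{s:time} and Theorem~\ref{t:lim} in Section~\ref{s:lim}. Appendix~\ref{s:bd} shows that the slowest mode cannot hide at the boundary. Appendix~\ref{s:cg} justifies the coarse-graining of the random field.

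\section{Preliminaries}\label{s:pre}

Constants $c,C>0$ never depend on the scale or the boundary condition, and distances are in the sup norm. We put $\Ec_A(f)=\sum_{x\in A}\Var_{\{x\}}(f)$ and define $\Ent_A$ in the same way as $\Var_A$. Both $\Var_A$ and $\Ent_A$ increase with $A$ and are subadditive over mutually non-adjacent sets. If $R$ is a rectangle with sides at most $n$, then $\Var_R(f)\le T(n)\Ec_R(f)$. To \emph{clip} a function at level $K$ means to replace $f$ by $(-K)\vee f\wedge K$.

\paragraph*{Spin correlations}
By \cite{DHN,CHI},
\begin{equation}\label{e:corr}
\pi(\sigma_x\sigma_y)\asymp(1+|x-y|)^{-1/4},\qquad\pi^+_{\Lambda_n}(\sigma_0)\asymp n^{-1/8}.
\end{equation}
Ding, Song and Sun \cite[Corollary 1.3]{DSS} proved that, in any finite ferromagnet, the covariance of two spins under an arbitrary field is at most its value at zero field. Together with the FKG and Griffiths inequalities, this gives
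\begin{equation}\label{e:DSS}
0\le\Cov(\sigma_x,\sigma_y)\le\pi(\sigma_x\sigma_y)\qquad\text{under every }\pi^\xi_{V,h}\text{ and }\pi_h.
\end{equation}
Write $m_n(u)=n^{-15/8}\sum_xu(x)\sigma_x$ and $m_n(A)=m_n(\ind_A)$. Call $F$ \emph{$K$-subgaussian} if $\log\Eb e^{\lambda(F-\Eb F)}\le K^2\lambda^2/2$ for all $\lambda$. Suppose that $|u|\le1$ is supported in a square of side $O(n)$. Then \eqref{e:DSS} bounds the second derivative of the log-Laplace transform of $m_n(u)$, so $m_n(u)$ is $C$-subgaussian under all these measures. Its mean is bounded by \eqref{e:corr} when $h=0$ and $V$ contains the square.

\paragraph*{Spatial mixing}
For disjoint $A,B\subset V$, contract each of $A$ and $B$ to a vertex. Let $\theta_V(A,B)$ be the correlation of the two resulting spins, with free boundary condition and no field. It is the FK probability that $A$ and $B$ are connected, and it increases with $V$, $A$ and $B$.

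\begin{lem}\label{l:mix}
Let $\theta=\theta_V(A,B)$. The following hold under every $\pi^\xi_{V,h}$.
\begin{enumerate}
\item[(i)] The conditional probability of any value of $\sigma_B$ changes by a factor of at most $(2/(1-\theta))^4$ when $\sigma_A$ is changed.
\item[(ii)] $(1-\theta)\Var(f)\le\Var_{V\setminus A}(f)+\Var_{V\setminus B}(f)$ for all $f$.
\item[(iii)] If $A$ lies in a square of side $n$ and $\dist(A,B)\ge\delta n$ with $\delta\le1$, then $1-\theta\ge e^{-C/\delta^2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Z(\zeta,\zeta')$ be the probability that $(\sigma_A,\sigma_B)=(\zeta,\zeta')$. Marginals inherit the FKG lattice condition, so
\[
0\le\log\frac{Z(\zeta,\zeta')Z(-,-)}{Z(\zeta,-)Z(-,\zeta')}\le\log\frac{Z(+,+)Z(-,-)}{Z(+,-)Z(-,+)}=:4J.
\]
Here $J$ is the effective coupling between the two contracted spins. After adding fields that centre both spins, their covariance is $\tanh J$. Hence $\tanh J\le\theta$ by \cite{DSS}. The factor in (i) is at most $e^{8J}$, which proves (i).

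The likelihood ratio between the laws of $\sigma_B$ given $\sigma_A\equiv+$ and $\sigma_A\equiv-$ varies by at most a factor $e^{4J}$. Their total variation distance is thus at most $\tanh J$. Conditional expectation therefore maps increasing functions of $\sigma_B$ to increasing functions of $\sigma_A$ and contracts their oscillation by $\theta$. The same holds with $A$ and $B$ exchanged. Increasing functions span, so by iteration the maximal correlation of $\sigma_A$ and $\sigma_B$ is at most $\theta$. It follows that $\Var\Eb[f|\sigma_A]+\Var\Eb[f|\sigma_B]\le(1+\theta)\Var f$, which is (ii).

For (iii), cover the sites at distance $\lfloor\delta n/2\rfloor$ from $A$ by $O(\delta^{-2})$ squares of side $\delta n/20$. By the RSW theorem \cite{DHN}, each is surrounded within its double by a dual FK circuit with probability at least $c$. Apply FKG. If $\delta n$ is bounded, close the edges around $A$ instead.
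\end{proof}

We refer to (i) and (iii) together as \emph{ratio mixing}. Up to a bounded factor, macroscopically separated sets of spins are independent, and the law of one is unaffected by fields or boundary conditions on the other. This also holds in infinite volume, by taking limits.

\paragraph*{Block decompositions}
Let $T_{LS}(N)$ be the best constant in $\Ent(f^2)\le T_{LS}(N)\Ec(f)$ for rectangles with sides at most $N$ and all boundary conditions. Part (i) below is the recursion of \cite{LS12}.

\begin{lem}\label{l:block}
There is $z_0<\infty$ such that the following hold for rectangles $R$ with sides at most $N$.
\begin{enumerate}
\item[(i)] For $10\le n\le N$ there are at most $C(N/n)^{z_0}$ rectangles $R_i\subset R$, with sides at most $n$, such that $\Var_R(f)\le C(N/n)^{z_0}\sum_i\Var_{R_i}(f)$. Also,
\begin{equation}\label{e:dbl}
T(N)\le C(N/n)^{z_0}T(n),\qquad1\le n\le N.
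\end{equation}
\item[(ii)] For $3/N\le\delta\le1$, we have $\Ent_R(f^2)\le4T_{LS}(\delta N)\Ec_R(f)+C\delta^{-3}\|f\|_2^2$.
\item[(iii)] If $T(n)\le C_0(n/N)^{8/5}T(N)$ for all $1\le n\le N$, then $T_{LS}(N)\le CC_0T(N)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply Lemma~\ref{l:mix}(ii) to the two end thirds of $R$ in its longer direction, and iterate.

For (ii), put $g=\lfloor\delta N/3\rfloor$. Let $A$ and $B$ consist of the columns whose index modulo $4g$ lies in $[0,g)$ and $[2g,3g)$ respectively. The law of $(\sigma_A,\sigma_B)$ is at most $e^{C/\delta^2}$ times the product of its marginals. Relative entropy with respect to a product is superadditive, so for $F\ge0$,
\[
\Ent\Eb[F|\sigma_A]+\Ent\Eb[F|\sigma_B]\le\Ent F+C\delta^{-2}\Eb F.
\]
Equivalently, $\Ent F\le\Ent_{R\setminus A}F+\Ent_{R\setminus B}F+C\delta^{-2}\Eb F$. Each of $R\setminus A$ and $R\setminus B$ consists of $O(1/\delta)$ non-adjacent strips. Repeat the argument with rows in every strip. This leaves four families of disjoint rectangles with sides at most $\delta N$, and proves (ii).

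Rothaus' inequality \cite{Ro} states that $\Ent(f^2)\le\Ent((f-\Eb f)^2)+2\Var f$. With (ii) it gives $T_{LS}(n)\le4T_{LS}(n/8)+CT(n)$ for $n\ge24$. Iterating proves (iii), since $4\cdot8^{-8/5}<1$.
\end{proof}

We call $N$ \emph{regular} if the hypothesis of (iii) holds with $C_0=1$.

\paragraph*{Disagreement percolation}
We use a form of cluster swapping \cite{Sh,AHP,DHX}. Sample $\sigma'\sim\pi^{\xi'}_{V,h}$ and $\sigma\sim\pi^\xi_{V,h}$ independently, with $\pm1$-valued boundary conditions. Mark each edge independently with probability $1-e^{-4\beta_c}$. Call an edge \emph{open} if it is marked and $\sigma'>\sigma$ at both ends. The open edges increase with $\sigma'$, $-\sigma$ and the marks, so they are positively associated.

Suppose $\xi\le\xi'$, and let $\Kc$ be the set of sites joined to $\partial V$ by open paths. Condition on the set $\{\sigma\ne\sigma'\}$ and on the common spins elsewhere. On this set $\sigma'$ is an Ising model at inverse temperature $2\beta_c$ with no field, and the marks give its Edwards--Sokal coupling. Clusters that miss the boundary thus carry independent symmetric signs. Define $\sigma^*$ to be $+$ on $\Kc$ and $\sigma$ elsewhere. Then
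\begin{equation}\label{e:swap}
\sigma^*\ge\sigma,\quad\text{and $\sigma^*$ has the same law as $\sigma'$ given $\Kc$ and its open edges.}
\end{equation}
If $\xi=\xi'$, the same representation gives $\Cov(\sigma_x,\sigma_y)=4\Pb(x\leftrightarrow y)$. The inequality $\Cov(\sigma_x,\sigma_y)\ge\Pb(x\leftrightarrow y)$ follows for $\pi_h$ by taking limits.

\begin{lem}\label{l:rsw}
Let $\sigma,\sigma'$ be independent samples of $\pi$. Rectangles of bounded aspect ratio have open crossings with probability at least $c$. The origin has an open path to distance $n$ with probability at least $cn^{-1/8}$.
\end{lem}

\begin{proof}
Write $H_r\phi(\zeta)=\pi^\zeta_{\Lambda_r}(\phi)$. Take $V=\Lambda_{8n}$, $\xi'=+$ and $\xi=-$. By \eqref{e:swap}, $\Pb(0\in\Kc)=\pi^+_V(\sigma_0)$ and
\[
2\pi^+_V(\sigma_0)\le\Pb(\Kc\cap\Lambda_{n+1}\ne\emptyset)\osc H_n\sigma_0.
\]
By \eqref{e:corr} and ratio mixing, the first identity proves the second claim. Likewise the inequality shows that the annulus $\Lambda_{4n}\setminus\Lambda_{n+1}$ is crossed with probability at least $c$ under $\pi\otimes\pi$. So is one of four rectangles, in its short direction. For positively associated percolation with the symmetries of $\Zb^2$, a lower bound on short crossings implies one on long crossings \cite[Theorem 1]{KT}.
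\end{proof}

For a function $\phi$ of $\sigma_{\Lambda_n}$, define the \emph{boundary influence}
\[
\Ic_n(\phi):=\pi^+_{\Lambda_{3n}}(\phi)-\pi^-_{\Lambda_{3n}}(\phi).
\]
The next lemma says that, seen from far away, an increasing observable is a multiple of the spin.

\begin{lem}\label{l:ratio}
There is $\kappa\in(0,1/2)$ such that, for every increasing function $\phi$ of $\sigma_{\Lambda_n}$, there is a number $A_\phi\asymp n^{1/8}\Ic_n(\phi)$ with
\[
\osc H_r(\phi-A_\phi\sigma_0)\le C\,\Ic_n(\phi)\,(n/r)^{1/8+\kappa},\qquad r\ge8n.
\]
\end{lem}

\begin{proof}
Let $\xi\le\xi'$ on $\partial\Lambda_{8n}$, and put $p=\Pb(\Kc\cap\Lambda_{3n+1}\ne\emptyset)$, which does not depend on $\phi$. We claim that
\begin{equation}\label{e:har}
c\,p\,\Ic_n(\phi)\le H_{8n}\phi(\xi')-H_{8n}\phi(\xi)\le p\,\Ic_n(\phi).
\end{equation}
The upper bound is \eqref{e:swap} applied to $H_{3n}\phi$. For the lower bound, let $O$ be the event that $\Kc$ contains an open circuit around the annulus $\Lambda_{3n}\setminus\Lambda_{2n}$. Intersect the event defining $p$ with the existence of open circuits in this annulus and in $\Lambda_{5n}\setminus\Lambda_{4n}$, and of an open path crossing both annuli. Lemma~\ref{l:rsw}, ratio mixing and FKG give $\Pb(O)\ge cp$.

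By \eqref{e:swap}, $\Eb[(\phi(\sigma')-\phi(\sigma))\ind_{O^c}]\ge0$. On $O$, condition on the outermost such circuit in $\Kc$, which is determined by the spins and marks on and outside it. Inside it, $\sigma'$ and $\sigma$ have $+$ and $-$ boundary conditions. The conditional mean of $\phi(\sigma')-\phi(\sigma)$ is thus at least $\Ic_n(\phi)$, and \eqref{e:har} follows.

We now use Birkhoff's contraction argument. Write $F\preceq G$ if $G-F$ is increasing. Let $r_0=8n$ and $r_{k+1}=8(r_k+1)$. Let $[u_k,v_k]$ be the smallest interval with
\[
u_kH_{r_k}\sigma_0\preceq H_{r_k}\phi\preceq v_kH_{r_k}\sigma_0.
\]
Applying \eqref{e:har} to $\phi$ and $\sigma_0$ shows that $u_0$ and $v_0$ are of order $n^{1/8}\Ic_n(\phi)$. Next apply \eqref{e:har} at scale $r_k+1$ to $\sigma_0$ and to the increasing functions $H_{r_k}(\phi-u_k\sigma_0)$ and $H_{r_k}(v_k\sigma_0-\phi)$. The influences of the last two add up to $v_k-u_k$ times that of $\sigma_0$. Hence the intervals are nested and $v_{k+1}-u_{k+1}\le(1-c)(v_k-u_k)$. Take $A_\phi$ to be their common point and use \eqref{e:corr}.
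\end{proof}

\paragraph*{Planted random fields}
Let $Q$ be finite, let $\sigma\sim\pi_h$, and let $(w_x)_{x\in Q}$ be Brownian motions independent of each other and of $\sigma$. The field \emph{planted} on $Q$ with strength $t$ is $Y^t_x=t\sigma_x+w_x(t)$. By Bayes' formula, the law of $\sigma$ given $Y^t$ is the RFIM $\pi_{h+Y^t}$. The same holds in finite volume. The martingale $\Eb[F|Y^t]$ has diffusion coefficients $\Cov(F,\sigma_x|Y^t)$, so
\begin{equation}\label{e:loc}
\frac{d}{dt}\Eb\Cov(F,G|Y^t)=-\sum_{x\in Q}\Eb\big[\Cov(F,\sigma_x|Y^t)\Cov(G,\sigma_x|Y^t)\big].
\end{equation}
Put $M_Q=\sum_{x\in Q}\sigma_x$ and $\chi_Q=\max_{x\in Q}\pi(\sigma_xM_Q)$. For increasing $F$, \eqref{e:loc}, \eqref{e:DSS} and Gronwall's inequality give
\begin{equation}\label{e:gron}
\Eb\Cov(F,M_Q|Y^t)\ge e^{-t\chi_Q}\Cov(F,M_Q).
\end{equation}

\begin{lem}\label{l:max}
Let $\phi$ be an increasing function of $\sigma_{\Lambda_n}$ with $|\phi|\le1$. If $\Cov_\pi(\phi,m_n(\Lambda_n))\ge\gamma$ with $\gamma\in(0,1]$, then $\Ic_n(\phi)\ge c\gamma^3$.
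\end{lem}

\begin{proof}
Plant a field on $Q=\Lambda_n$, so that $\chi:=\chi_Q\asymp n^{7/4}$, and let $m'=m_n(\Lambda_{4n}\setminus\Lambda_{3n})$. For $x\in Q$ put
\[
u_x=\Cov(\phi,\sigma_x|Y^t),\qquad v_x=\Cov(m',\sigma_x|Y^t),\qquad v^0_x=\pi(m'\sigma_x)\asymp n^{-1/8}.
\]
By FKG and \eqref{e:DSS}, we have $u_x\ge0$, $\sum_xu_x^2\le\chi$ and $0\le v_x\le v_x^0$. For $t\chi\le1$, \eqref{e:gron} gives
\[
\Eb\sum_xu_xv_x^0\ge c\gamma\chi,\qquad\Eb\sum_x(v^0_x-v_x)^2\le(\max_xv^0_x)\,t\chi\sum_xv_x^0\le Ct\chi^2.
\]
By Cauchy--Schwarz, $\Eb\sum_xu_xv_x\ge c\gamma\chi$ for $t\le c\gamma^2/\chi$. Integrating \eqref{e:loc} and using FKG, we obtain $\Cov_\pi(\phi,m')\ge c\gamma^3$. Finally, $\Cov_\pi(\phi,m')=\Cov_\pi(H_{3n}\phi,m')\le C\Ic_n(\phi)$.
\end{proof}

\section{Screening by a random field}\label{s:scr}

In this section we show that a planted field of near-critical strength screens boundary conditions. We deduce that slow observables are close to functions of the magnetisation field.

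\subsection{Slow observables and the magnetisation field}

Let $\ell$ be a large power of two, and partition $\Zb^2$ into square \emph{tiles} of side $\ell$. Let $Q_i$ be the central square of side $\ell/2$ in tile $i$. To \emph{observe} a finite set of tiles is to plant a field $Y$ of strength $s=\ell^{-7/4}$ on the union $Q$ of their central squares. The noise in $Y$ has size $\ell^{-7/8}$, as in \cite{BS}.

\begin{lem}\label{l:scr}
Fix $w,\eps>0$. For all large $N$ there is $\ell\in[c(w,\eps)N,\,wN/100]$ with the following property. Let $D\subset V$ be rectangles with sides at most $N$ and $\dist(D,V^c)\ge wN$. Observe the tiles that come within $wN/8$ of the contour at distance $\lfloor wN/2\rfloor$ from $D$. Then
\[
\Eb\max_{\xi,\xi'\in\{\pm1\}^{\partial V}}\big\|\pi^\xi_{V,Y}|_D-\pi^{\xi'}_{V,Y}|_D\big\|_{TV}\le\eps.
\]
Here the spins that generate $Y$ may be sampled from $\pi$ or from any $\pi^\zeta_R$ with $R\supset V$.
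\end{lem}

Cut each $Q_i$ into $k^2$ equal squares, where $k$ is a power of two. Let $\Pi$ replace a function on $Q$ by its averages over these squares.

\begin{lem}\label{l:cg}
Fix $C_0,\eps>0$. There is $k$ such that, for all large $\ell$, all sets of observed tiles within a square of side $C_0\ell$, and all $f$ with $|f|\le1$,
\[
\Eb|\pi_Y(f)-\pi_{\Pi Y}(f)|\le\eps,\qquad\text{where $Y$ is generated from }\sigma\sim\pi.
\]
\end{lem}

Lemma~\ref{l:scr} is proved in the next subsection, and Lemma~\ref{l:cg} in Appendix~\ref{s:cg}. In Lemma~\ref{l:cg}, either occurrence of $\pi$ (the tilted measure or the one generating $Y$) may be replaced by any $\pi^\xi_R$ with $\dist(Q,R^c)\ge\ell$. Indeed, the law of $\sigma_Q$ then has a density $\rho\in[c,C]$ with respect to $\pi$. For $h$ supported on $Q$ we have $\pi^\xi_{R,h}(f)=\pi_h(\rho\bar f)/\pi_h(\rho)$, where $\bar f=\pi^\xi_R(f|\sigma_Q)$.

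\begin{prp}\label{p:meas}
Fix $C_0,\eps>0$. There is $K$ such that the following holds under $\pi^\xi_{R_N}$, for all large $N$ and all $\xi$. Suppose that $|f|\le1$ and
\[
T(n)\Ec(f)\le C_0(n/N)^{8/5},\qquad1\le n\le N.
\]
Then there are disjoint squares $b_1,\dots,b_j\subset R_N$ with $j\le K$, and a $K$-Lipschitz function $G:\Rb^j\to[-1,1]$, such that $\|f-G(m_N(b_1),\dots,m_N(b_j))\|_2\le\eps$.
\end{prp}

\begin{proof}
We choose $M$ large, and then $\rho$, $w$ and $\eps'$ small, in this order. Place an $M\times M$ array of squares $D_i$ in $R_N$, separated from one another and from $R_N^c$ by corridors of width about $3wN$. Let $U$ be the union of the corridors.

We first show that $f$ hardly depends on $\sigma_U$. Let $A$ and $B$ consist of the sites $x\in U$ for which $x_1+x_2$ modulo $4\rho N$ lies in $[0,\rho N)$ and $[2\rho N,3\rho N)$ respectively. A path in $U$ from $A$ to $B$ runs the length of one of $O(M/\rho)$ fixed pieces of corridor of length $\rho N/20$. Each piece offers $c\rho/w$ well-separated chances of a blocking dual FK crossing. By \cite{DHN}, $\theta_U(A,B)\le C(M/\rho)e^{-c\rho/w}\le1/2$. The components of $U\setminus A$ and $U\setminus B$ lie in rectangles with sides at most $C\rho N$ and bounded overlap. Lemma~\ref{l:mix}(ii) gives
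\[
\Var_U(f)\le CT(C\rho N)\Ec(f)\le C\rho^{8/5}.
\]

Let $D_i^+$ be the $N/M$-neighbourhood of $D_i$ in $R_N$. By Lemma~\ref{l:mix} again, $\Var_{U\cup D_i}(f)\le C\Var_U(f)+C\Var_{D_i^+}(f)$. Put $\bar f=\Eb[f|\sigma_{U^c}]$ and $f_i=\Eb[f|\sigma_{(U\cup D_i)^c}]$. Then
\[
\sum_i\|\bar f-f_i\|_2^2\le CM^2\rho^{8/5}+CM^{-8/5}.
\]

Apply Lemma~\ref{l:scr}, with error $\eps'$, to each $D_i$ and its $wN$-neighbourhood $V_i$. Given $Y$ and the spins outside $\bigcup V_i$, the configurations $\sigma_{D_i}$ are independent. Their joint law given $Y$ alone is therefore within expected total variation distance $M^2\eps'$ of a product law. Since $f_i$ does not depend on $\sigma_{D_i}$, the Efron--Stein inequality for this product law gives
\[
\Eb\Var(\bar f|Y)\le\sum_i\|\bar f-f_i\|_2^2+CM^4\eps'.
\]
Thus $\Eb\Var(f|Y)$ is as small as we wish. By Lemma~\ref{l:cg}, $f$ is within $\eps$ in $L^2$ of $F(\Pi Y):=\pi^\xi_{R_N,\Pi Y}(f)$, and hence of $\Eb[F(\Pi Y)|\sigma]$. On an averaging square $b$, the value of $N^{15/8}\Pi Y$ is a bounded multiple of $m_N(b)$ plus an independent Gaussian variable with variance of order one. So $\Eb[F(\Pi Y)|\sigma]$ has the required form.
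\end{proof}

\subsection{Proof of Lemma \ref{l:scr}}

Let $r=2^j\ell$ and $x\in r\Zb^2$. Consider disagreement percolation in $x+\Lambda_{4r}$ with field $Y$. Let $p_x(Y)$ be the probability that $x+\Lambda_{2r}$ contains an open path of diameter at least $r$, maximised over pairs of boundary conditions. Put $q_j=\Eb p_0(Y)$, where $Y$ is generated from $\pi$ and all tiles meeting $\Lambda_{4r}$ are observed. We show that $q_j\to0$ uniformly in $\ell$.

Observe an $n\times n$ array of tiles, and write $M_i=M_{Q_i}$. Estimating $M_Q$ by $s^{-1}\sum_xY_x$ gives
\begin{equation}\label{e:sus}
\sum_{i,i'}\Eb\Cov(M_i,M_{i'}|Y)=\Eb\Var(M_Q|Y)\le|Q|/s\le n^2\ell^{15/4}.
\end{equation}
All terms are non-negative. Let $\Pb_Y$ denote disagreement percolation for two samples of $\pi_Y$. We claim that, for tiles $i,i'$ at distance at least $10\ell$,
\begin{equation}\label{e:conn}
\Eb\,\Pb_Y(i\leftrightarrow i')\le C\ell^{-15/4}\,\Eb\Cov(M_i,M_{i'}|Y).
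\end{equation}

Let $Y'$ be $Y$ with its values on $Q_i\cup Q_{i'}$ set to zero. The event $\{i\leftrightarrow i'\}$ is determined at distance at least $\ell/4$ from $Q_i\cup Q_{i'}$. By ratio mixing, $\Pb_Y(i\leftrightarrow i')\le C\Pb_{Y'}(i\leftrightarrow i')$. For $x\in Q_i$, consider the event that $x$ is joined to an open circuit around tile $i$, all within distance $\ell/8$ of the tile. The field $Y'$ vanishes within $\ell/4$ of the tile. By Lemma~\ref{l:rsw} and ratio mixing, this event has $\Pb_{Y'}$-probability at least $c\ell^{-1/8}$. The same holds for $y\in Q_{i'}$, so FKG gives
\[
\Cov(\sigma_x,\sigma_y|Y')\ge\Pb_{Y'}(x\leftrightarrow y)\ge c\ell^{-1/4}\Pb_{Y'}(i\leftrightarrow i').
\]
Sum over $x$ and $y$. Then restore the field on $Q_i$ and $Q_{i'}$ by two applications of \eqref{e:gron}, noting that $s\chi_{Q_i}\le C$. This proves \eqref{e:conn}.

For $j\ge6$, an open path of diameter at least $r$ in $x+\Lambda_{2r}$ connects at least $c4^j$ pairs of tiles at distance between $r/4$ and $4r$. By ratio mixing, such a path exists with $\Pb_Y$-probability at least $cp_x(Y)$. For large $n$ there are $cn^24^{-j}$ choices of $x$, and each pair of tiles is counted for boundedly many $(j,x)$. Combining \eqref{e:sus} with \eqref{e:conn} and letting $n\to\infty$, we obtain
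\begin{equation}\label{e:sumq}
\sum_{j\ge6}q_j\le C.
\end{equation}

A path of diameter $64r$ contains subpaths of diameter $r$ in two squares $x+\Lambda_{2r}$ and $x'+\Lambda_{2r}$ with $|x-x'|\ge60r$. Given the spins outside $x+\Lambda_{4r}$ and $x'+\Lambda_{4r}$, this has probability at most $p_x(Y)p_{x'}(Y)$. By ratio mixing for the spins that generate $Y$, the mean of this product is at most $Cq_j^2$. A union bound gives $q_{j+6}\le Cq_j^2$, and similarly $q_{j+1}\le Cq_j$. By \eqref{e:sumq}, $Cq_j\le1/2$ for some bounded $j$. Hence $q_j\to0$ uniformly in $\ell$.

Finally, take a power of two $r\in[wN/200,wN/100]$ and put $\ell=2^{-j}r$. By \eqref{e:swap}, the distance between $\pi^+_{V,Y}|_D$ and $\pi^\xi_{V,Y}|_D$ is at most the probability that $\Kc$ meets $D$. An open path from $\partial V$ to $D$ crosses the contour. So this probability is at most $\sum_xp_x(Y)$, summed over the $O(1/w)$ points $x\in r\Zb^2$ within $r$ of the contour. By ratio mixing, the mean of the sum is at most $C(w)q_j$ under each of the permitted laws. Choose $j$ large. \qed

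\section{Local slow observables}\label{s:slow}

Call $\phi$ \emph{$(n,\gamma)$-admissible} if it is an increasing function of $\sigma_{\Lambda_n}$ with $|\phi|\le1$ and $\Ic_n(\phi)\ge\gamma$. Let $e_\gamma(n)$ be the minimum of $\Ec(\phi)$ over such $\phi$. In this section all expectations and Dirichlet forms are taken under $\pi$.

\begin{lem}\label{l:avg}
Let $\phi$ be $(n,\gamma)$-admissible, and let $\phi_x$ be its translate by $x$. For $N\ge n$ and $|u|\le1$ supported in $\Lambda_N$, put
\[
\psi=N^{-15/8}\sum_xu(x)\,\frac{\phi_x-\pi(\phi)}{A_\phi}.
\]
Then, with constants depending only on $\gamma$:
\begin{enumerate}
\item[(i)] $\psi-m_N(u)$ is centred and $C(n/N)^\kappa$-subgaussian;
\item[(ii)] $\Ec(\psi)\le C(n/N)^{7/4}\Ec(\phi)$;
\item[(iii)] changing the spins in a square of side $100n$ changes $\psi$ by at most $C(n/N)^{15/8}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $A_\phi\ge c\gamma n^{1/8}$, and a square of side $100n$ affects $O(n^2)$ translates. This gives (iii), and (ii) follows by Cauchy--Schwarz.

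For (i), let $K=N/n$ and cover $\Lambda_N$ by a grid of $O(K^2)$ squares $b$ of side $n$. Then $\psi-m_N(u)=K^{-15/8}\sum_b\rho_b$, where
\[
\rho_b=n^{-15/8}\sum_{x\in b}u(x)\Big(\frac{\phi_x-\pi(\phi)}{A_\phi}-\sigma_x\Big).
\]
For $j\ge0$, let $\rho_b^j$ be the conditional mean of $\rho_b$ given the spins outside the concentric square of radius $10\cdot2^jn$. Put $\rho_b^{-1}=\rho_b$. Lemma~\ref{l:ratio} gives $|\rho_b^j|\le C2^{-j(1/8+\kappa)}$ for $j\ge0$.

Fix $j\ge0$ with $2^j\le K$. Split the squares $b$ into $O(4^j)$ classes of size $O(K^24^{-j})$, so that within a class the concentric squares are non-adjacent. Given the spins outside them, the variables $\rho_b^{j-1}-\rho_b^j$ in a class are independent, centred and $C2^{-j(1/8+\kappa)}$-subgaussian. Subgaussian constants are subadditive. Bounding the last conditional means in sup norm, we find that $\sum_b\rho_b$ is subgaussian with constant
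\[
C\sum_{2^j\le K}4^j\cdot K2^{-j}\cdot2^{-j(1/8+\kappa)}+CK^2K^{-1/8-\kappa}\le CK^{15/8-\kappa}.\qedhere
\]
\end{proof}

By \eqref{e:corr}, $\Ic_N(m_N(\Lambda_{N/2}))\ge c$, and this survives clipping at a large fixed level $K_0$. Take $u=\ind_{\Lambda_{N/2}}$ in Lemma~\ref{l:avg}, so that $\psi$ is increasing. By (i) and ratio mixing, the clipped $\psi$ has nearly the same influence once $N/n$ is large. Clipping does not increase $\Ec$. Dividing by $K_0$, we obtain an absolute constant $\gamma_1>0$ with the following properties. The quantity
\[
e(n):=e_{\gamma_1}(n)
\]
is finite for all $n$, and for every $\gamma>0$ there are $C_\gamma,K_\gamma$ with
\begin{equation}\label{e:super}
e(N)\le C_\gamma(n/N)^{7/4}e_\gamma(n)\qquad\text{for }N\ge K_\gamma n.
\end{equation}

To compare Dirichlet forms under unbounded tilts, we will need slow cutoff functions.

\begin{lem}\label{l:cut}
Let $L\ge1$, and suppose that $T(n)e(n)\le L$ for all $n\le N$. Let $|u|\le1$ be supported in $\Lambda_N$, and let $K$ exceed a large absolute constant. There is a $[0,1]$-valued function $\eta$ of $\sigma_{\Lambda_{2N}}$, equal to $1$ on $\{|m_N(u)|\ge K\}$, such that
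\[
\pi(\eta)\le Ce^{-cK^2},\qquad\Ec(\eta)\le Ce^{-cK^2}L/T(N).
\]
\end{lem}

\begin{proof}
Let $j_0=\lceil\log_2N\rceil$ and $n_j=\lceil2^{-j}N\rceil$. For $0\le j<j_0$, let $\psi_j$ be given by Lemma~\ref{l:avg} from a minimiser for $e(n_j)$. Put $\psi_{-1}=0$, $\psi_{j_0}=m_N(u)$ and $D_j=\psi_j-\psi_{j-1}$. Then $D_j$ is centred and $C2^{-\kappa j}$-subgaussian. By \eqref{e:dbl}, $\Ec(D_j)\le C2^{z_0j}L/T(N)$.

Choose $K_j=cK2^{-\kappa j/2}$ with $2\sum_jK_j\le K$, and set
\[
\eta_j=(|D_j|/K_j-1)_+\wedge1,\qquad\eta=\max_{0\le j\le j_0}\eta_j.
\]
Since $\sum_jD_j=m_N(u)$, we have $\eta=1$ on $\{|m_N(u)|\ge K\}$. The bound on $\pi(\eta)$ follows from $\pi(|D_j|>K_j/2)\le2\exp(-cK^22^{\kappa j})$.

Let $\nabla_x$ denote the change under a flip at $x$. Suppose that $\nabla_x\eta_j\ne0$. By Lemma~\ref{l:avg}(iii), we then have $|D_j|>K_j/2$ however the spins in $x+\Lambda_{20n_j}$ are modified. The latter event is determined outside $x+\Lambda_{20n_j}$, while $\nabla_xD_j$ is determined inside $x+\Lambda_{4n_j}$. By ratio mixing,
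\[
\Ec(\eta_j)\le CK_j^{-2}\,\Ec(D_j)\,\pi(|D_j|>K_j/2).
\]
Summing over $j$ and using $\Ec(\eta)\le\sum_j\Ec(\eta_j)$ completes the proof.
\end{proof}

\section{Relaxation and mixing times}\label{s:time}

\subsection{Proof of Theorem \ref{t:time}}

The main step is to show that
\begin{equation}\label{e:key}
\sup_nT(n)e(n)<\infty.
\end{equation}
It rests on the following improvement lemma, which is proved in the next subsection.

\begin{lem}\label{l:imp}
There is an absolute constant $\gamma_2>0$ with the following property. Let $N\to\infty$ and $L\to\infty$ along a sequence on which $N$ is regular and $T(n)e(n)\le L$ for all $n\le N$. Then $\min_{n\le N}e_{\gamma_2}(n)=o(L/T(N))$.
\end{lem}

Suppose that \eqref{e:key} fails. There is then a sequence $N'\to\infty$ along which
\[
L:=T(N')e(N')=\max_{n\le N'}T(n)e(n)\to\infty.
\]
Let $K=K_{\gamma_1}\vee K_{\gamma_2}$. For $n\le N'/K$, \eqref{e:super} gives
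\begin{equation}\label{e:rec}
T(n)\le L/e(n)\le C(n/N')^{7/4}T(N').
\end{equation}
Let $N$ maximise $n^{-8/5}T(n)$ over $n\le N'/K$. Then $N$ is regular, and $T(N)\ge c(N/N')^{8/5}T(N')$ by \eqref{e:dbl}. Since $8/5<7/4$, comparison with \eqref{e:rec} gives $N\ge cN'$ and $T(N)\ge cT(N')$. Now \eqref{e:super} and Lemma~\ref{l:imp} yield
\[
e(N')\le C\min_{n\le N}e_{\gamma_2}(n)=o(L/T(N')).
\]
This contradicts the definition of $L$, and proves \eqref{e:key}.

For the rest of the proof we may assume that $N$ is large. Let $n=\lfloor N/8\rfloor$, and translate a minimiser $\phi$ for $e(n)$ to the centre of $R_N$. By ratio mixing, under $\pi^\xi_{R_N}$ we have $\Ec(\phi)\le Ce(n)$ and $\gamma_1\le C\Var(\phi)^{1/2}$. Therefore
\[
\trel(R_N,\xi)\ge c/e(n)\ge cT(n)\ge cT(N).
\]
In particular $T(n)\asymp1/e(n)$, so \eqref{e:super} gives $T(n)\le C(n/N)^{7/4}T(N)$. Lemma~\ref{l:block}(iii) then gives
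\begin{equation}\label{e:LS}
T_{LS}(n)\le CT(n)\qquad\text{for all }n.
\end{equation}

Since $\tmix\ge\trel\log2$, it remains to bound $\tmix$ from above. Let $F_t$ be the density at time $t$ from any initial state, and let $H=\Ent F_t$. Then $H\le CN^2$ and $dH/dt\le-4\Ec(\sqrt{F_t})$. By Lemma~\ref{l:block}(ii) and \eqref{e:LS},
\[
H\le C\delta^{7/4}T(N)\,\Ec(\sqrt{F_t})+C_1\delta^{-3},\qquad3/N\le\delta\le1.
\]
While $H\ge2C_1$, take $\delta=(2C_1/H)^{1/3}$ to obtain $dH/dt\le-cH^{19/12}/T(N)$. So $H\le2C_1$ by time $CT(N)$, whatever its initial value. From then on $H$ decays at rate $c/T(N)$ by \eqref{e:LS}. Pinsker's inequality gives $\tmix\le CT(N)$. \qed

\subsection{Proof of Lemma \ref{l:imp}}

All constants in this proof are absolute. In particular, they do not depend on $L$.

\paragraph*{Step 1: a slow function that depends on the bulk}
Let $(R,\xi)$ attain $T(N)$, and work under $\pi_R^\xi$. The semigroup preserves increasing functions, and these span. Hence there is an increasing eigenfunction $f$ with mean $0$, variance $1$ and $\Ec(f)=1/T(N)$.

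Apply Lemma~\ref{l:bd} to the four sides in turn, with successively smaller $\eps$. This gives a rectangle $R'$ with $\dist(R',R^c)\ge cN$ and $\Var_{R'}(f)\ge c$. By Lemma~\ref{l:block}(i), after a translation there is $n\asymp N$ such that
\[
B:=\Lambda_n\quad\text{satisfies}\quad\Lambda_{100n}\subset R,\qquad\Var_B(f)\ge c.
\]
By Lemma~\ref{l:block}(iii), $\Ent(f^2)\le C$, so clipping at a large fixed level changes $f$ little in $L^2$. After clipping and rescaling, $f$ is increasing and
\[
|f|\le1,\qquad\Var_B(f)\ge c,\qquad\Ec(f)\le1/T(N).
\]

Condition on $\sigma_{B^c}$. With probability at least $c$, the conditional variance of $f$ is at least $c$ and its conditional Dirichlet form in $B$ is at most $C/T(N)$. On this event, Proposition~\ref{p:meas} applies in $B$. It gives a Lipschitz function $G$ of block magnetisations with $\Cov(f,G|\sigma_{B^c})\ge c$. Since $Cm_n(B)-G$ is increasing, FKG gives $\Cov(f,m_n(B)|\sigma_{B^c})\ge c$.

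Let $g$ be $m_n(B)$, clipped at a large fixed level and rescaled so that $|g|\le1$. We conclude that
\[
\Gamma:=\Cov(f,g|\sigma_{B^c})\in[0,1]\quad\text{satisfies}\quad\pi^\xi_R(\Gamma)\ge c_1
\]
for some $c_1>0$. Put $c_2=(c_1/10)^2$.

\paragraph*{Step 2: a screening tilt}
Apply Lemma~\ref{l:scr} with $D=B$, $V=\Lambda_{3n}$, scale $6n+1$, $w=1/4$ and a small fixed $\eps$. Generate $Y$ from $\pi_R^\xi$. Then
\[
\Eb\,\pi^\xi_{R,Y}(\Gamma)\ge c_1,\qquad\Eb\big[\pi^+_{V,Y}(g)-\pi^-_{V,Y}(g)\big]\le2\eps.
\]
By Lemma~\ref{l:cg}, replacing $Y$ by $\Pi Y$ changes these means by at most $\eps$. The vector $n^{15/8}\Pi Y$ is tight. Markov's inequality thus provides a deterministic field $h$ with
\[
\pi^\xi_{R,h}(\Gamma)\ge c_1/3,\qquad\pi^+_{V,h}(g)-\pi^-_{V,h}(g)\le c_2/10.
\]
It has the form $\sum_xh_x\sigma_x=\sum_b\lambda_bm_n(b)$, with $|\lambda_b|\le C$ and boundedly many disjoint squares $b\subset V\setminus B$. Define
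\[
W=\prod_b\exp\big(\max(\lambda_bm_n(b),-K_1)\big).
\]
Let $\nu$, $\nu^+$ and $\nu^-$ be the tilts by $W$ of $\pi^\xi_R$, $\pi^+_V$ and $\pi^-_V$. Let $\nu^0$ be the marginal on $V$ of the tilt of $\pi$ by $W$. Since the $m_n(b)$ are subgaussian, we can fix $K_1$ so that
\begin{equation}\label{e:tilt}
\nu(\Gamma)\ge c_1/4,\qquad\nu^+(g)-\nu^-(g)\le c_2/8.
\end{equation}
We have $c\le W\le\exp(C\max_b|m_n(b)|)$, and the normalising constants lie in $[c,C]$. A convex function of a sum of spins is supermodular, so all four measures satisfy the FKG lattice condition. Since $W$ does not depend on $\sigma_B$, FKG gives $\Cov_\nu(f,g)\ge\nu(\Gamma)\ge c_1/4$.

\paragraph*{Step 3: the tilted dynamics is slow}
Apply Lemma~\ref{l:cut} at scale $3n$ to each $u=\ind_b$, with $K=\sqrt{\log L}$. Let $\eta$ be the maximum of the resulting functions, and put $\tilde f=f(1-\eta)$. By ratio mixing, the bounds of that lemma also hold under $\pi^\xi_R$. Hence $\nu(\eta)\to0$, and eventually $\Cov_\nu(\tilde f,g)\ge c_1/5$.

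If a flip changes $\tilde f$, then $W\le e^{CK}$ before or after the flip. The weight of this flip in $\Ec_\nu$ is at most the smaller of the two $\nu$-probabilities. Therefore
\[
\Ec_\nu(\tilde f)\le Ce^{CK}\,\frac{1+Le^{-cK^2}}{T(N)}=:\frac{c_2}{t},\qquad\text{where}\quad\frac1t=o\Big(\frac L{T(N)}\Big).
\]
Let $P$ be the Glauber semigroup of $\nu$. By the spectral theorem, $\|\tilde f-P_t\tilde f\|^2_{L^2(\nu)}\le t\Ec_\nu(\tilde f)\le c_2$. Thus $\Cov_\nu(\tilde f,P_tg)\ge c_1/10$, and
\begin{equation}\label{e:auto}
\Cov_\nu(g,P_{2t}g)=\Var_\nu(P_tg)\ge c_2.
\end{equation}

\paragraph*{Step 4: localisation}
Run the Glauber dynamics $X,X^0,X^\pm$ of $\nu,\nu^0,\nu^\pm$ with the same clocks and uniform variables in $V$. The update probabilities of $X^\pm$ are monotone. At any given configuration on $V$, those of $X$ and $X^0$ lie between them. The coupled chain thus has a stationary version in which $X|_V$ and $X^0$ lie between $X^-$ and $X^+$ at all times.

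By \eqref{e:tilt}, $\Eb|g(X_s)-g(X_s^0)|\le c_2/8$ for every $s$. The autocovariances of $g(X)$ and $g(X^0)$ therefore differ by at most $c_2/2$. Let $P^0$ be the semigroup of $X^0$, and put $\phi=P^0_{2t}g$. This is an increasing function of $\sigma_V$ with $|\phi|\le1$. By \eqref{e:auto} and the spectral theorem,
\[
\Cov_{\nu^0}(\phi,g)\ge c_2/2,\qquad\Ec_{\nu^0}(\phi)\le1/t.
\]
A mean conditional variance is a minimal squared $L^2$ distance, and $\pi|_V\le C\nu^0$. Hence $\Ec_\pi(\phi)\le C/t=o(L/T(N))$.

It remains to bound the influence of $\phi$ from below. We have $\Cov_{\nu^0}(\phi,g)=\Cov_\pi(\phi,G)$, where now $G=W(g-\nu^0(g))/\pi(W)$. Clipping $W$ in the numerator at a large fixed level changes this covariance by at most $c_2/4$. It also makes $G$ a $C$-Lipschitz function of $m_n(B)$ and the $m_n(b)$. Then $Cm_{3n}(V)-G$ is increasing, so $\Cov_\pi(\phi,m_{3n}(V))\ge c$ by FKG. Lemma~\ref{l:max} shows that $\phi$ is $(3n,\gamma_2)$-admissible for an absolute $\gamma_2>0$. Since $3n\le N$, the proof is complete. \qed

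\section{Tightness and the Markov property}\label{s:lim}

\subsection{Proof of Theorem \ref{t:lim}}

We need the following estimate, whose proof is deferred. Its exponent does not depend on $p$.

\begin{lem}\label{l:hol}
There is $\kappa_1>0$ such that, for all $p\ge2$, all $t\in[0,1]$ and all $|u|\le1$ on $R_N$,
\[
\big\|m_N(u)(X_{t\tau_a})-m_N(u)(X_0)\big\|_p\le C_p(t+a)^{\kappa_1}.
\]
\end{lem}

\paragraph*{Tightness and continuity}
By the wavelet characterisation in \cite[Section 2]{FM}, each seminorm $\|\Phi\|$ of $\Cc^\alpha_{loc}(\Omega)$ is bounded by $C\sup_j2^{\alpha j}\max|Z_j|$. The maximum is over $O(4^j)$ coefficients $Z_j=4^j\langle\Phi,\varphi(2^j(\cdot-x))\rangle$, with $\varphi$ in a finite family of bounded compactly supported functions. For $\Phi=\Phi^a_t$ we have $\|Z_j\|_p\le C_p2^{j/8}$. By Lemma~\ref{l:hol}, the increment of $Z_j$ over time $t$ has $L^p$ norm at most $C_p4^j(t+a)^{\kappa_1}$. Take a geometric mean of the two bounds, with small weight on the second. Since $\alpha<-1/8$, we obtain $\kappa_2>0$ such that, for all large $p$,
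\[
\Eb\|\Phi^a_t-\Phi^a_s\|^p\le C_p(|t-s|+a)^{\kappa_2p},\qquad|t-s|\le1.
\]

Let $k=2z_0+6$. For distinct $s,t\in a^k\Zb$, the right side is at most $C_p|t-s|^{\kappa_2p/k}$. The one-time marginals are tight. By Kolmogorov's criterion, the linear interpolations along this grid are tight and their limits are locally H\"older continuous. The total update rate is $N^2\tau_a\le Ca^{-2-z_0}$. So on a bounded time interval, with probability $1-O(a^2)$, no grid interval contains two updates. On this event $\Phi^a$ always equals its value at an adjacent grid time. This proves tightness and (i).

\paragraph*{The Markov property}
Let $\Phi$ be the limit along a subsequence. It inherits stationarity and reversibility, and its marginal law is $\mu_\Omega$.

Let $f_a$ be uniformly bounded functions of the spins with $\Ec(f_a)\le C/\tau_a$, and let $\eps>0$. We claim that, along a further subsequence, there is a bounded continuous $G$ on $\Cc^\alpha_{loc}(\Omega)$ with
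\begin{equation}\label{e:app}
\limsup_{a\downarrow0}\|f_a(X_0)-G(\Phi_0^a)\|_2\le\eps.
\end{equation}
Indeed, Proposition~\ref{p:meas} applies by Theorem~\ref{t:time}. Along a subsequence, the number of squares is constant, the rescaled squares converge, and the Lipschitz functions converge locally uniformly. By \eqref{e:corr} and \eqref{e:DSS}, the indicators of the squares can be replaced by fixed functions in $C_c^\infty(\Omega)$ at an arbitrarily small cost in $L^2$.

Let $F$ be bounded and continuous, and let $t>0$. The function $f_a(\sigma)=\Eb[F(\Phi^a_t)|X_0=\sigma]$ satisfies $\Ec(f_a)\le\|F\|_\infty^2/(t\tau_a)$, so \eqref{e:app} applies. Let $\Psi$ be a bounded continuous function of the field at finitely many times up to $s$. The Markov property of $X$ gives, in the limit,
\[
\big|\Eb\big[\Psi\,(F(\Phi_{s+t})-G(\Phi_s))\big]\big|\le\eps\|\Psi\|_2.
\]
Thus $\Eb[F(\Phi_{s+t})\mid\Phi_r,\,r\le s]$ is within $\eps$ in $L^2$ of a function of $\Phi_s$. As $\eps$ is arbitrary, (ii) follows.

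\paragraph*{Convergence to equilibrium}
The inequality $\Cov(F(\Phi_0^a),F(\Phi^a_t))\le e^{-t}\Var F(\Phi^a_0)$ passes to the limit, so the gap is at least $1$. Conversely, let $f_a$ be a normalised eigenfunction with eigenvalue $1/\tau_a$. By \eqref{e:LS}, the variables $f_a^2$ are uniformly integrable. After clipping, we may therefore apply \eqref{e:app} to $f_a$. The resulting $G$ satisfies
\[
\Var G(\Phi_0)=1+O(\eps),\qquad\Cov(G(\Phi_0),G(\Phi_1))=e^{-1}+O(\eps).
\]
Hence the gap is exactly $1$.

Finally, $\tmix\le C\tau_a$ implies that, for bounded continuous $F$ and $G$,
\[
|\Cov(G(\Phi_0^a),F(\Phi_t^a))|\le Ce^{-ct}\|F\|_\infty\Eb|G(\Phi_0^a)|.
\]
This passes to the limit and extends to bounded measurable $F,G$ by approximation, which proves (iii). \qed

\subsection{Proof of Lemma \ref{l:hol}}

We start with a second moment bound. Let $X^*$ be the stationary dynamics for some $\pi_V^\zeta$. Let $|u|\le1$ be supported in a square of side $n$ at distance at least $5n$ from $V^c$. For $1\le K\le n$, take $\psi$ from Lemma~\ref{l:avg}, built from a minimiser for $e(\lceil n/K\rceil)$. By ratio mixing, \eqref{e:key} and \eqref{e:dbl}, we have $\|\psi-m_n(u)\|_2\le CK^{-\kappa}$ and $\Ec(\psi)\le CK^{z_0}/T(n)$. Also $\Eb(\psi(X^*_s)-\psi(X^*_0))^2\le2s\Ec(\psi)$. Optimising over $K$ gives $\kappa_3>0$ with
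\begin{equation}\label{e:L2}
\|m_n(u)(X^*_s)-m_n(u)(X^*_0)\|_2\le C\big(s/T(n)+1/n\big)^{\kappa_3}.
\end{equation}

We upgrade this by dominating $X$ with independent dynamics in small cells. By linearity we may assume $u\ge0$. We bound the positive part of the increment; the negative part is treated in the same way with the signs exchanged. Put $s=t\tau_a$ and $\delta=(t+a)^{\kappa_4}$, with $\kappa_4$ small. We may assume that $\delta$ is small, since $m_N(u)$ has bounded moments.

Partition $R_N$ into a grid of rectangles $V$ with sides between $\delta N$ and $2\delta N$. Let $X^V$ be the dynamics in $V$ with $+$ boundary condition, started from $X_0|_V$ and driven by the same updates as $X$. Then $X|_V\le X^V$. The increment is thus at most $\delta^{15/8}\sum_VD_V$, where
\[
D_V=\big[m_{\delta N}(u\ind_V)(X_s^V)-m_{\delta N}(u\ind_V)(X_0)\big]_+.
\]
We claim that, conditionally on $X_0$ outside $V$,
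\begin{equation}\label{e:DV}
\Eb D_V\le C\delta,\qquad\|D_V\|_p\le C_p.
\end{equation}
The conditional law of $\sigma=X_0|_V$ is some $\pi^\xi_V$, and $X_s^V$ is stochastically dominated by $\pi^+_V$. This gives the second bound.

For the first bound, divide $V$ into squares $b$ of side $n=\lfloor\delta^3N\rfloor$ at distance at least $5n$ from $V^c$, and a boundary layer of width $O(n)$. By \eqref{e:corr} and \eqref{e:DSS}, the layer contributes at most $C(\delta^2)^{7/8}\le C\delta$.

Fix $b$. Take an independent $\sigma'\sim\pi_V^+$ and independent marks, and form $\sigma^*$ as in \eqref{e:swap}. Run the dynamics $X^*$ for $\pi_V^+$ from $\sigma^*$, with the same updates. It is stationary and dominates $X^V$. Let $O$ be the event that $\sigma'$ has a circuit of $-$ spins around $b$, within distance $n$ of $b$. By Lemma~\ref{l:rsw} and ratio mixing, $\Pb(O)\ge c$. The event $O$ is independent of $X^V$. On $O$ the set $\Kc$ misses $b$, so $\sigma^*=\sigma$ on $b$. With $m=m_n(u\ind_b)$, it follows that
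\[
\Pb(O)\,\Eb\big[m(X^V_s)-m(X_0)\big]_+\le\Eb\big|m(X_s^*)-m(X_0^*)\big|.
\]
By \eqref{e:L2} and \eqref{e:dbl}, all the squares together contribute at most $C\delta^{-C}(t+a)^{\kappa_3}$. This is at most $C\delta$ if $\kappa_4$ is small enough, which proves \eqref{e:DV}.

Split the $O(\delta^{-2})$ cells into four classes of non-adjacent cells. Given $X_0$ outside a class, the variables $D_V$ in that class are independent. Rosenthal's inequality and \eqref{e:DV} give $\|\sum_VD_V\|_p\le C_p\delta^{-1}$. The lemma follows with $\kappa_1=7\kappa_4/8$. \qed

\appendix

\section{Boundary layers}\label{s:bd}

In this appendix we show that a thin boundary layer relaxes too quickly to account for $T(N)$.

\begin{lem}\label{l:bd}
For every $\eps>0$ there are $w,C>0$ such that the following holds for all large regular $N$. Let $R$ be a rectangle with sides at most $N$, with any boundary condition. Let $R'$ be obtained from $R$ by deleting the layer of width $wN$ along one side. Then for all $f$,
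\[
\Var_R(f)\le\eps\,T(N)\Ec_R(f)+C\Var_{R'}(f).
\]
\end{lem}

\begin{proof}
Place $R$ in $[0,N]^2$ with the chosen side on the horizontal axis. For an interval $I$, let $R(I)$ consist of $R'$ and the sites of the layer whose first coordinate lies in $NI$. Put $v(I)=\Var_{R(I)}(f)$. For $I=[x,x+\rho)\subset[-1,3]$, let $I_1=[x,x+3\rho/5)$ and $I_2=[x+2\rho/5,x+\rho)$. We claim that, for fixed $I$, small $w$ and large $N$,
\begin{equation}\label{e:split}
0.58\,v(I)\le v(I_1)+v(I_2).
\end{equation}

By Lemma~\ref{l:mix}(ii), it suffices to show that $\theta\le0.42$ for the parts of the layer above $I\setminus I_1$ and $I\setminus I_2$. By monotonicity, we may work in $[-4N,4N]\times[0,4N]$ and contract the two full rectangles of height $wN$ above these intervals. This gives an FK model in a quadrilateral with two wired and two free sides.

Chelkak and Smirnov \cite[Theorem 6.1]{CS} show that, with loop-symmetric weights, the probability $p$ of a crossing between the wired sides converges to
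\[
\frac{\sqrt{1-\sqrt{1-u}}}{\sqrt{1-\sqrt u}+\sqrt{1-\sqrt{1-u}}},
\]
where $u$ is the conformal cross-ratio of the quadrilateral. This limit is less than $1/2$ when $u<1/2$. In the half-plane, our two intervals have cross-ratio $(2/5)^2/(3/5)^2=4/9$. Shrinking the domain increases their extremal distance, so $u<1/2$ for small $w$. Wiring the two sides separately multiplies the relative weight of non-crossing configurations by $\sqrt2$. For large $N$, therefore,
\[
\theta\le\frac{p}{p+\sqrt2(1-p)}\le\frac1{1+\sqrt2}<0.42.
\]
This proves \eqref{e:split}.

Fix $k$ and put $\rho=3(3/5)^k$. Let $x$ be a multiple of $\rho$ in $[-1,0]$, so that $v([x,x+3))=\Var_R(f)$. Iterating \eqref{e:split} bounds $\Var_R(f)$ by $0.58^{-k}\sum_Iv(I)$, summed over $2^k$ intervals of length $\rho$. Only finitely many intervals occur, so a single $w\le\rho$ serves for all of them.

For each final interval $I$, let $B_I$ be the $\rho N$-neighbourhood in $R$ of $R(I)\setminus R'$. Lemma~\ref{l:mix} gives
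\[
v(I)\le C\Var_{B_I}(f)+C\Var_{R'}(f)\le CT(4\rho N)\Ec_{B_I}(f)+C\Var_{R'}(f).
\]
The intervals move rigidly with $x$, so the average of $\Ec_{B_I}(f)$ over $x$ is at most $C\rho\,\Ec_R(f)$. Since $N$ is regular, we obtain
\[
\Var_R(f)\le C\Big(\frac2{0.58}\Big(\frac35\Big)^{13/5}\Big)^kT(N)\Ec_R(f)+C_k\Var_{R'}(f).
\]
The number raised to the power $k$ is less than $0.92$. Choose $k$ large.
\end{proof}

\section{Coarse-graining the random field}\label{s:cg}

In this appendix we prove Lemma~\ref{l:cg}. We compare both $\pi_Y(f)=\Eb[f|Y]$ and $\pi_{\Pi Y}(f)$ with $\Eb[f|\Pi Y]$. Inner products are taken in $\Rb^Q$, and limits are taken as $\ell\to\infty$ and then $k\to\infty$.

\paragraph*{Removing the fine modes}
Let $\Eb_0$ refer to the law under which the $Y_x$ are independent $N(0,s)$ variables. Put
\[
Z_f=\pi\big(fe^{\langle Y,\sigma\rangle-s|Q|/2}\big),\qquad\bar Z_f=\Eb_0[Z_f|\Pi Y].
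\]
The planted law of $Y$ has density $Z_1$, and the two conditional means are $Z_f/Z_1$ and $\bar Z_f/\bar Z_1$. Hence
\[
\Eb\big|\Eb[f|Y]-\Eb[f|\Pi Y]\big|\le\Eb_0|Z_f-\bar Z_f|+\Eb_0|Z_1-\bar Z_1|.
\]
For $|f|\le1$, Gaussian integration gives
\begin{equation}\label{e:rep}
\Eb_0(Z_f-\bar Z_f)^2\le\pi^{\otimes2}\big|e^{s\langle\sigma,\sigma'\rangle}-e^{s\langle\sigma,\Pi\sigma'\rangle}\big|.
\end{equation}

Both exponentials are bounded in $L^2$. Indeed, Jensen's inequality $\Eb_0\bar Z_1^2\le\Eb_0Z_1^2$ at strength $2s$ gives
\[
\pi^{\otimes2}e^{2s\langle\sigma,\Pi\sigma'\rangle}\le\pi^{\otimes2}e^{2s\langle\sigma,\sigma'\rangle}\le\cosh(2s)^{|Q|}\sum_{I\subset Q}(2s)^{|I|}\,\pi\Big(\prod_{x\in I}\sigma_x\Big)^2\le C\sum_j\frac{C^j(j!)^{1/4}}{j!}.
\]
The last step uses Griffiths' inequality and the bound of \cite[Lemmas 8.1 and 8.3]{CSZ}, recalled in \cite[Lemma 2.1]{BS}. That bound says that the rescaled $j$-point function with $+$ boundary condition has squared $L^2$ norm at most $C^j(j!)^{1/4}$.

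Let $\Sigma=(\pi(\sigma_x\sigma_y))_{x,y\in Q}$. The difference of the exponents in \eqref{e:rep} has second moment at most $s^2\|(1-\Pi)\Sigma\|_{HS}^2$. After rescaling by $\ell$, the kernel $\ell^{1/4}\Sigma$ converges in $L^2$ to a multiple of the Euclidean kernel $|x-y|^{-1/4}$, by \cite{CHI} and \eqref{e:corr}. So this second moment tends to zero, and so does \eqref{e:rep}.

\paragraph*{Removing the quadratic term}
The law of $\sigma$ given $\Pi Y$ is $\pi_{\Pi Y}$ tilted by $e^{-s|\Pi\sigma|^2/2}$. Let $\delta=1/(2k)$, and write $m_b=m_{\delta\ell}(b)$ for the averaging squares $b$. The centred version of $s|\Pi\sigma|^2/2$ is
\[
\Xi=\tfrac12\delta^{7/4}\sum_b\big(m_b^2-\pi(m_b^2)\big).\]
If the joint law of $(\sigma,\Pi Y)$ is tilted by $e^\Xi$, the conditional law of $\sigma$ becomes exactly $\pi_{\Pi Y}$. It therefore suffices to show that $e^\Xi\to1$ in $L^1(\pi)$. Since $\Xi$ is centred and $e^x-1-x>0$ for $x\ne0$, this follows once $\limsup\pi(e^\Xi)\le1$.

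By \cite[Theorem 1.1]{CHI}, the rescaled two-point function with $+$ boundary condition has a conformally covariant limit. Normalised so that the full-plane limit is $|x-y|^{-1/4}$, it is given in the upper half-plane by
\[
\frac{(v^{-1}+v)^{1/2}}{(4\operatorname{Im}x\operatorname{Im}y)^{1/8}},\qquad v=\Big|\frac{x-y}{x-\bar y}\Big|^{1/2}.
\]
Near the centre of the unit disc it is therefore $|x-y|^{-1/4}(1+O(|x-y|))$. Let $D_b$ be the disc of radius $\delta^{1/2}\ell$ concentric with $b$. Two-point functions are largest under the $+$ boundary condition. So for large $\ell$ and all $\xi$,
\[
\pi^\xi_{D_b}(m_b^2)-\pi(m_b^2)\le C\delta^{1/2}.
\]
As $m_b$ is subgaussian with bounded mean, for $0\le\lambda\le c$ we obtain
\[
\log\pi^\xi_{D_b}\big(e^{\lambda(m_b^2-\pi(m_b^2))}\big)\le C\lambda\delta^{1/2}+C\lambda^2.
\]

Split the squares $b$ into $O(\delta^{-1})$ classes of size $O(\delta^{-1})$, with non-adjacent discs in each class. Apply H\"older's inequality across the classes, which leads to $\lambda=O(\delta^{3/4})$, and conditional independence within each class. This gives
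\[
\log\pi(e^\Xi)\le C\delta^{-1}(\delta^{5/4}+\delta^{3/2})\le C\delta^{1/4},
\]
which tends to zero. Lemma~\ref{l:cg} follows. \qed

\end{document}
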